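\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{result}{Result}[section]
\newtheorem{lem}[result]{Lemma}
\newtheorem{prp}[result]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[result]{Remark}
\newtheorem{defn}{Definition}

\title{Behrend's construction is optimal for long averages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the largest subset of $\{1,\dots,N\}$ with only constant solutions to $x_1+\dots+x_k=ky$ has size $N\exp(-(2\sqrt2+o(1))\sqrt{\log k\log N})$ whenever $(\log N)^{\omega(1)}\le k\le N^{o(1)}$. In this range Behrend's construction is therefore best possible, down to the constant $2\sqrt2$.
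\end{abstract}

\maketitle

\section{Introduction}

Call a set \textit{$k$-average-free} if every solution in it to
\begin{equation}\label{average}
x_1+\dots+x_k=ky
\end{equation}
has $x_1=\dots=x_k=y$ (the variables are allowed to repeat). Write $a_k(N)$ for the size of the largest $k$-average-free subset of $\{1,\dots,N\}$. Thus $a_2(N)=r_3(N)$ is the extremal function for three-term progressions.

The construction of Behrend \cite{behrend} shows that, for $2\le k\le N^{o(1)}$,
\begin{equation}\label{behrend bound}
a_k(N)\ge N\exp\Bigl(-(2\sqrt2+o(1))\sqrt{\log k\log N}\Bigr).
\end{equation}
For $k=2$, the constant $2\sqrt2$ stood for almost eighty years. It was lowered by Hunter \cite{hunter} and by Elsholtz, Hunter, Proske and Sauermann \cite{EHPS} (see also \cite{ER}). Upper bounds of the shape $N\exp(-(\log N)^c)$ were proved for $k\ge5$ in \cite{SShk}, for $k\ge3$ in \cite{SSis}, and for $k=2$ by Kelley and Meka \cite{KM} (see also \cite{raghavan}). They all have $c<1/2$, so they place no limit on how far the constant can be lowered.

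We prove that for long averages it cannot be lowered at all.

\begin{thm}\label{main}
Suppose that $\log k/\log\log N\to\infty$ and $\log k/\log N\to0$ as $N\to\infty$. Then
\[a_k(N)=N\exp\Bigl(-(2\sqrt2+o(1))\sqrt{\log k\log N}\Bigr).\]
\end{thm}

To our knowledge, this is the first setting in which a bound of the form \eqref{behrend bound} is shown to have the correct constant.

\begin{rmk}
Our proof needs $k$ to exceed a power of $\log N$. It falls short of the central case of fixed $k$, and in particular gives no new bound for $r_3(N)$. Section~\ref{short} explains where the restriction enters.
\end{rmk}

\subsection{Additional discussion}

The bound \eqref{behrend bound} comes from a family of constructions, one for each dimension. We use the version with a paraboloid in place of a sphere, as in Bosznay \cite{bosznay}.

\begin{prp}\label{lower}
For all integers $N,D\ge1$ and $k\ge2$, we have
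\[a_k(N)\ge4^{-D}\bigl(N/k^D\bigr)^{D/(D+2)}.\]
\end{prp}
\begin{proof}
We may assume $N\ge Dk^D$, since otherwise the right-hand side is less than $1$. Let $M:=\lfloor(N/(Dk^D))^{1/(D+2)}\rfloor$, and send $x\in\{0,\dots,M-1\}^D$ to
\[1+\sum_{i=1}^Dx_i(kM)^{i-1}+|x|^2(kM)^D\le Dk^DM^{D+2}\le N.\]
Adding $k$ digits smaller than $M$ produces no carry in base $kM$. So a solution to \eqref{average} among these $M^D$ integers gives vectors with $\sum_ix^{(i)}=ky$ and $\sum_i|x^{(i)}|^2=k|y|^2$. Hence $\sum_i|x^{(i)}-y|^2=0$.
\end{proof}

Ignoring the factor $4^{-D}$ and choosing the best dimension, we get density $\exp(-\BB(N,k))$, where
\[\BB(N,k):=\min_{D\in\Z_{\ge0}}\frac{D^2\log k+2\log N}{D+2}.\]
We shall prove that this is the right density, even when $k$ is a power of $N$.

\begin{prp}\label{main bound}
Let $N$ be sufficiently large, let $(\log N)^{4000}\le k\le N$, and set $\ep:=\sqrt{10\log\log N/\log k}$. Then
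\[(1-15\ep)\BB(N,k)\le\log\frac{N}{a_k(N)}\le(1+\ep)\BB(N,k).\]
\end{prp}

For $D\ge1$, the fraction defining $\BB(N,k)$ lies between $(D-2)\log k+\frac{2\log N}{D+2}$ and $D\log k+\frac{2\log N}{D}$ (and the lower estimate also holds for $D=0$). Therefore
\[\BB(N,k)=2\sqrt{2\log k\log N}+O(\log k),\]
and Theorem~\ref{main} follows. We also see that $\log(N/a_k(N))$ has order $\sqrt{\log k\log N}$ as soon as $k\ge(\log N)^{4000}$. If instead $k=N^{\theta+o(1)}$ for a fixed $\theta\in(0,1)$, then
\[\frac{\log a_k(N)}{\log N}\longrightarrow\max_{D\ge1}\frac{D(1-D\theta)}{D+2}.\]

\subsection{Outline of ideas}

The closest earlier result is due to Pham and Zakharov \cite{PZ}. They showed that a subset of $\{1,\dots,N\}$ in which no element is an average of \textit{distinct} other elements has size at most $N^{1/4+o(1)}$. Using a structure theorem of Conlon, Fox and Pham \cite{CFP}, they place the set in a lattice of bounded dimension. There it must be nearly in convex position, which leads to a density increment. We follow this plan.

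The difficulty is that our dimension $d$ is not bounded. Both $d$ and the number of steps can be of order at least $\sqrt{\log N/\log k}$, and a step may gain no more than a factor of $k$ in density. So we cannot afford to lose $2^d$ in a step, as one does when applying Freiman-type theorems or covering a ball by cubes. We arrange that all losses in density are powers of $\log N$.

We keep our set inside a ball in a lattice, and use two main moves. They match the two losses in Proposition~\ref{lower}.
\begin{itemize}
\item Suppose that no sumset of order slightly below $k$ contains a small ball of lattice points. Then some character is constant to within about $1/k$ on nearly all of the set. Unwrapping this character adds one dimension and multiplies the density by almost $k$, unless it reveals some cheaper way to make progress. The old ball does not have to shrink.
\item Otherwise the set lies in a thin convex shell. We then pass to a cap of radius $\lambda$ and height about $\lambda^2$. This keeps a $\lambda^{d-1}$-fraction of the set and multiplies the density by almost $\lambda^{-2}$.
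\end{itemize}
Unwrapping a character is a classical device from Freiman's work (see \cite{bilu}). The caps come from Dudley's method of approximating a convex body through a parallel surface \cite{dudley}, which we use with an averaging argument in place of a net.

\section{Preliminaries}\label{prelim}

\subsection{General notation}

Logarithms are natural, and $[N]:=\{1,\dots,N\}$. We write $|x|$ for Euclidean length and $\|t\|$ for the distance from $t\in\R$ to $\Z$. The $m$-fold sumset of $A$ is $mA$. The volume of the unit ball in $\R^d$ is $\omega_d$, with $\omega_0=1$. Comparing the ball with a double cone and a cylinder gives
\[\tfrac2d\,\omega_{d-1}\le\omega_d\le2\omega_{d-1}.\]

\subsection{Lattice notation}

For a lattice $\Lambda$, we write $\det\Lambda$ for its covolume in its span, $\Lambda^*$ for its dual, and $\lambda_1(\Lambda)$ for the length of its shortest non-zero vector. The zero lattice has $\det=1$ and $\lambda_1=\infty$. We use three standard facts about a lattice $\Lambda\subset\R^d$ of rank $d\ge1$.
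\begin{itemize}
\item (Minkowski) We have $\det\Lambda\ge(\lambda_1(\Lambda)/\sqrt d)^d$.
\item (Duality) If $U$ is a subspace spanned by vectors of $\Lambda$, then $\det(\Lambda\cap U)=\det\Lambda\cdot\det(\Lambda^*\cap U^\perp)$.
\item (Transference, \cite{banaszczyk}) Every point of $\R^d$ is within distance $d/(2\lambda_1(\Lambda^*))$ of $\Lambda$.
\end{itemize}

\subsection{Parameters}

From now on $N,k,\ep$ are as in Proposition~\ref{main bound}. We set
\[n:=\log N,\qquad K:=k^\ep,\qquad\beta:=4\log K,\qquad j:=\lfloor k/K^3\rfloor.\]
Since $n^{-1/2}\le\ep\le1/20$, we have
\begin{equation}\label{parameters}
K^\ep=n^{10},\qquad K\ge n^{200},\qquad j\ge K^6.
\end{equation}
We use \eqref{parameters}, and the fact that $n$ is large, without further comment.

\section{Main Argument}

\subsection{Setup}

\begin{defn}
A \textit{configuration} of dimension $d\ge0$ is a pair $(\Lambda,A)$, where $\Lambda\subset\R^d$ is a lattice of rank $d$, and $A$ is a non-empty subset of the closed unit ball which lies in one coset of $\Lambda$. Its \textit{volume} and \textit{potential} are
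\[V:=\frac{\omega_d}{\det\Lambda},\qquad\Phi:=\log\frac V{|A|}+\beta d.\]
It is \textit{thick} if $d\le n$ and $\lambda_1(\Lambda^*)\ge n^2$. It is \textit{admissible} if moreover $|A|\le N$ and $\Phi\le n+\beta$.
\end{defn}

Thickness ensures that volume controls the number of lattice points.

\begin{lem}\label{count}
In a thick configuration, a ball of radius $r\ge1$ contains at most $2r^dV$ points of any coset of $\Lambda$. In particular $\Phi\ge\beta d-1$. In an admissible configuration, $d\le n-1$ and $V\le N^2$.
\end{lem}
\begin{proof}
We may assume $d\ge1$. By transference, the Voronoi cells of these points lie in a ball of radius $r+1/(2d)$. So there are at most $(r+1/(2d))^dV\le2r^dV$ points. Taking $r=1$ gives $|A|\le2V$, and so $\Phi\ge\beta d-1$. In the admissible case we get $\beta(d-1)\le n+1$, and $\log V=\log|A|+\Phi-\beta d\le2n$.
\end{proof}

\begin{defn}
A \textit{move} replaces $(\Lambda,A)$ by a configuration $(\Lambda',A')$ such that some affine map sends $A'$ injectively into $A$. Its \textit{gain} and \textit{loss} are
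\[g:=\Phi-\Phi',\qquad\ell:=\log(|A|/|A'|).\]
(Primes always refer to the new configuration.)
\end{defn}

When moves are composed, their gains and losses add. If a translation-invariant linear equation has only constant solutions in $A$, then the same is true in $A'$.

In Section~\ref{obtaining} we prove the following.

\begin{prp}\label{increment}
Let $(\Lambda,A)$ be admissible of dimension $d$, where $A$ is $k$-average-free and $|A|\ge2$. Then there is a move to a thick configuration with $g\ge1/2$, such that either
\begin{enumerate}
\item $d'=d+1$, $g\ge(1-8\ep)\log k$ and $\ell\le\ep g$; or
\item $d'\le d$ and $\ell\le\bigl(\frac{d-1}2+\ep d\bigr)g$.
\end{enumerate}
\end{prp}

\subsection{Finishing things off}\label{finishing}

\begin{proof}[Proof of Proposition~\ref{main bound}]
Write $\BB:=\BB(N,k)$, and let $D$ attain the minimum defining it. If $D=0$, the second inequality is trivial. Otherwise $\BB\ge\frac13D\log k$, and Proposition~\ref{lower} gives
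\[\log(N/a_k(N))\le\BB+D\log4\le(1+\ep)\BB.\]

For the first inequality, let $A\subset[N]$ be $k$-average-free of size $a_k(N)$, and put $L:=\log(N/|A|)$. The map $x\mapsto2x/N-1$ turns $A$ into an admissible configuration of dimension $1$, with $\Lambda=\frac2N\Z$, $V=N$ and $\Phi=L+\beta$.

Apply Proposition~\ref{increment} for as long as possible. Neither the potential nor the size of the set increases, so every configuration is admissible. By Lemma~\ref{count}, the total gain is at most
\[G:=L+\beta+1.\]
Each move gains at least $1/2$, so the process ends, necessarily at a set of size one. The total loss is therefore $\log|A|=n-L$.

Let $u$ be the number of moves of type (1). Every dimension which occurs is at most $u+1$, and the moves of type (2) have total gain at most $G-(1-8\ep)u\log k$. Summing the losses gives
\[n-L\le\frac u2\bigl(G-(1-8\ep)u\log k\bigr)+\ep(u+1)G.\]
As $L\le G$, this implies
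\[2n+(1-8\ep)u^2\log k\le(1+2\ep)(u+2)G.\]
By the definition of $\BB$, we get $(1+2\ep)G\ge(1-8\ep)\BB$, and so $G\ge(1-10\ep)\BB$. Finally, $k\le N$ gives $\BB\ge\log k$. Hence $\beta+1\le5\ep\BB$, and $L\ge(1-15\ep)\BB$.
\end{proof}

\section{Obtaining the increment}\label{obtaining}

Our first lemma restores thickness by lowering the dimension. The term $\beta d$ in the potential pays for this.

\begin{lem}\label{slicing}
Let $(\Lambda,A)$ be a configuration of dimension $d\le n$. There are a sublattice $\Gamma\subset\Lambda^*$, of some rank $t\ge0$, and a move to a thick configuration of dimension $d-t$, with
\[\ell\le t\log(3n^2),\qquad g\ge t\bigl(\beta-\log(3n^3)\bigr)+\log\det\Gamma.\]
Moreover:
\begin{itemize}
\item if $\lambda_1(\Lambda^*)\ge K^{-2}$, then $g\ge t\log K$ and $\ell\le\ep g$;
\item if some non-zero $\xi\in\Lambda^*$ takes at most $3n^2$ values on $A$, then we may take $t\ge1$.
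\end{itemize}
\end{lem}
\begin{proof}
Suppose that a non-zero $\xi\in\Lambda^*$ takes at most $3n^2$ values on $A$. This happens whenever the configuration is not thick, since the values $\langle\xi,x\rangle$ lie in $[-|\xi|,|\xi|]$ and differ by integers. Keep the points with the most popular value, project them orthogonally to $\xi^\perp$, and replace $\Lambda$ by $\Lambda\cap\xi^\perp$. This move lowers the dimension by one and loses at most $\log(3n^2)$.

Repeat for as long as possible, say $t$ times. We end with a thick configuration whose lattice is $\Lambda\cap U$, for a subspace $U$ of codimension $t$. Put $\Gamma:=\Lambda^*\cap U^\perp$. Duality gives $V'\le n^tV/\det\Gamma$, which yields the bound on $g$.

If $\lambda_1(\Lambda^*)\ge K^{-2}$, then $\det\Gamma\ge(nK^2)^{-t}$ by Minkowski's theorem. So $g\ge t\log K$, while $\ell\le t\log(n^{10})=\ep t\log K$.
\end{proof}

Next we show that the sumsets of $A$ fill a small ball, unless one character prevents it.

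\begin{lem}\label{filling}
Let $(\Lambda,A)$ be admissible of dimension $d$, with $|A|\ge2$. Then one of the following holds.
\begin{enumerate}
\item[(a)] There are $\gamma\in\R^d$ with $\dist(\gamma,\Lambda^*)\ge1/(24d)$, a point $x_0\in A$, and a set $A_1\subset A$ with $|A_1|\ge(1-3/n)|A|$, such that
\[\|\langle\gamma,x-x_0\rangle\|\le1/j\qquad\text{for all }x\in A_1.\]
\item[(b)] There are $1\le h\le k/K^2$ and $s\in hA$ such that, for each $v\in\Lambda$ with $|v|\le4d$, the point $s+v$ is a sum of $h$ elements of $A$ which are not all equal.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma~\ref{count}, $|mA|\le2m^nN^2$ for all $m\ge1$. Hence some $2\le m\le n^3$ satisfies $|(m-1)A|\ge(1-1/n)|mA|$, for otherwise the $\lfloor n^3\rfloor$-fold sumset would have size at least $\exp(n^2-1)$. For each $x\in A$, the set $x+(m-1)A$ then covers at least a $(1-1/n)$-fraction of $mA$. By averaging, there is $w\in mA$ for which
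\[A_0:=\{x\in A:w-x\in(m-1)A\}\]
has size at least $(1-1/n)|A|$. Note that $|A_0|\ge2$ and that
\begin{equation}\label{absorb}
w+A_0-A_0\subset mA.
\end{equation}

Let $R:=\lceil n^4\rceil$ and
\[Z:=\sum_{i=1}^R(t_i-t_i')(x_i-x_i')\in\Lambda,\]
where $t_i,t_i'\in[j]$ and $x_i,x_i'\in A_0$ are independent and uniform. Fourier inversion gives, for $v\in\Lambda$,
\begin{equation}\label{inversion}
\PP(Z=v)=\int_{\R^d/\Lambda^*}\varphi(\gamma)^R\cos(2\pi\langle\gamma,v\rangle)\,d\gamma,
\end{equation}
where $d\gamma$ is the Haar probability measure and
\[\varphi(\gamma):=\E_{x,x'\in A_0}\Bigl|\frac1j\sum_{t=1}^j\exp\bigl(2\pi it\langle\gamma,x-x'\rangle\bigr)\Bigr|^2\in[0,1].\]

\textit{Case 1: $\varphi(\gamma)>1-1/n$ for some $\gamma$ with $\dist(\gamma,\Lambda^*)\ge1/(24d)$.} The quantity inside the expectation is at most $1/4$ when $\|\langle\gamma,x-x'\rangle\|>1/j$. So such pairs have proportion at most $4/(3n)$. Fixing a suitable $x'=x_0$ gives (a).

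\textit{Case 2: there is no such $\gamma$.} Since $\varphi\ge0$, formula \eqref{inversion} shows that $0$ is a most likely value of $Z$. Also $|Z|\le2Rj\le N$. By Lemma~\ref{count},
\[\int\varphi^R=\PP(Z=0)\ge(2N^dV)^{-1}\ge\exp(-2n^2).\]
Let $v\in\Lambda$ have $|v|\le4d$. The cosine in \eqref{inversion} is at least $1/2$ when $\dist(\gamma,\Lambda^*)<1/(24d)$, and elsewhere $\varphi^R\le\exp(-n^3)$. Thus
\[\PP(Z=v)\ge\tfrac12\exp(-2n^2)-\tfrac32\exp(-n^3)>0.\]
So $v$ is a sum of $Rj$ elements of $A_0-A_0$. Appending a non-zero element of $A_0-A_0$ and its negative, we write $v=v_1+\dots+v_J$, where $J:=Rj+2$ and the $v_i\in A_0-A_0$ are not all equal.

Take $s:=Jw$ and $h:=Jm\le2n^7j\le k/K^2$. Then $s+v=\sum_i(w+v_i)$. By \eqref{absorb}, each $w+v_i$ is a sum of $m$ elements of $A$. These $J$ sums are not all equal, so neither are the $h$ summands. This gives (b).
\end{proof}

In case (a) we make progress while keeping almost all of the set.

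\begin{lem}\label{lifting}
If Lemma~\ref{filling}(a) holds, then there is a move to a thick configuration with $g\ge1/2$ and $\ell\le\ep g$. Either $d'\le d$, or $d'=d+1$ and $g\ge(1-8\ep)\log k$.
\end{lem}
\begin{proof}
Passing to $A_1$ loses at most $4/n\le\ep/2$.

\textit{Case 1: $|q\gamma-\xi|\le K^2/j$ for some integer $1\le q\le K^2$ and some $\xi\in\Lambda^*$.} Then $|\gamma-\xi/q|\le K^{-4}<1/(24d)$, so $\xi/q\notin\Lambda^*$. Hence
\[\Lambda':=\{v\in\Lambda:\langle\xi,v\rangle\in q\Z\}\]
has index at least $2$ in $\Lambda$. For $x\in A_1$, we have
\[\|\langle\xi/q,x-x_0\rangle\|\le1/j+2K^{-4}<1/q,\]
which forces $x-x_0\in\Lambda'$. The move to $(\Lambda',A_1)$ therefore gains at least $\log2-4/n\ge1/2$. As $(\Lambda')^*\subset q^{-1}\Lambda^*$, the first bullet of Lemma~\ref{slicing} applies, and finishes this case.

\textit{Case 2: there are no such $q,\xi$.} Put $a:=\sqrt{d/(d+1)}$ and $b:=j/\sqrt{d+1}$. For $x\in A_1$, let $r(x)$ be the integer nearest to $\langle\gamma,x-x_0\rangle$. Define subsets of $\R^{d+1}$ by
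\begin{align*}
\Lambda'&:=\bigl\{\bigl(av,\,b(r-\langle\gamma,v\rangle)\bigr):v\in\Lambda,\ r\in\Z\bigr\},\\
A'&:=\bigl\{\bigl(ax,\,b(r(x)-\langle\gamma,x-x_0\rangle)\bigr):x\in A_1\bigr\}.
\end{align*}
The set $A'$ lies in one coset of $\Lambda'$, and it lies in the unit ball because $a^2+b^2/j^2=1$. Forgetting the last coordinate and dividing by $a$ sends $A'$ injectively into $A$, so this is a move. Since $\det\Lambda'=a^db\det\Lambda$ and $a^d\ge1/2$, we have $V'\le nV/j$. The gain is thus at least $\log(j/(2n))-\beta$.

Now apply Lemma~\ref{slicing}, obtaining $\Gamma\subset(\Lambda')^*$ of rank $t$. The two moves together lead to dimension $d+1-t$, and they satisfy
\begin{equation}\label{combined}
\ell\le\frac4n+t\log(3n^2),\qquad g\ge\log\frac{j\det\Gamma}{2n}+(t-1)\beta-t\log(3n^3).
\end{equation}
If $t=0$, then $g\ge\log k-8\log K=(1-8\ep)\log k$, and we are done. If $t\ge1$, then $\ell\le\ep t\log K$, so it suffices to prove $g\ge t\log K$.

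The dual lattice $(\Lambda')^*$ consists of the vectors
\[\bigl((q\gamma-\xi)/a,\ q/b\bigr)\qquad(q\in\Z,\ \xi\in\Lambda^*).\]
The non-zero ones with $q=0$ have length at least $n^2$. Those with $q\ne0$ have length at least $K^2/j$: look at the first component if $|q|\le K^2$, and at the second otherwise. So for $t=1$ we have $\det\Gamma\ge K^2/j$, and \eqref{combined} gives $g\ge\log(K^2/(6n^4))\ge\log K$.

For $t\ge2$, let $\Gamma_0$ be the sublattice of $\Gamma$ on which $q=0$. Minkowski's theorem gives $\det\Gamma_0\ge1$. Either $\Gamma=\Gamma_0$, or $\det\Gamma$ equals $\det\Gamma_0$ times the least positive last coordinate of a vector in $\Gamma$. In both cases $\det\Gamma\ge1/j$. Now \eqref{combined} gives $g\ge(4(t-1)-\ep t)\log K\ge t\log K$.
\end{proof}

It remains to deal with sets in a thin convex shell.

\begin{lem}\label{shell}
Let $(\Lambda,A)$ be thick of dimension $d\ge1$. Suppose that $Q$ is a non-empty compact convex subset of the unit ball, and that
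\[0<\dist(x,Q)\le2K^{-2}\qquad\text{for all }x\in A.\]
Then there is a move to a thick configuration with $d'\le d$, $g\ge1/2$ and $\ell\le\bigl(\frac{d-1}2+\ep d\bigr)g$.
\end{lem}
\begin{proof}
Set $\lambda:=1/K$ and $\rho:=1/d$. Let $p(z)$ be the point of $Q$ nearest to $z$. Recall that $p$ is $1$-Lipschitz, and that
\begin{equation}\label{normal}
\langle z-p(z),\,y-p(z)\rangle\le0\qquad\text{for all }y\in Q.
\end{equation}
For $x\in A$, let $x^*$ be the point at distance $\rho$ from $p(x)$ on the ray from $p(x)$ through $x$. Then $p(x^*)=p(x)$. So the ball of radius $\lambda$ about $x^*$ lies in
\[S:=\{z:\rho-\lambda\le\dist(z,Q)\le\rho+\lambda\}.\]

Write $Q_r$ for the $r$-neighbourhood of $Q$. Shrinking $Q_{\rho+\lambda}$ about a point of $Q$, by the factor $\frac{\rho-\lambda}{\rho+\lambda}\ge1-2d\lambda$, puts it inside $Q_{\rho-\lambda}$. Hence
\[\vol(S)\le2d^2\lambda\vol(Q_{\rho+\lambda})\le2d^2\lambda(1+2/d)^d\omega_d\le15d^2\lambda\,\omega_d.\]
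Let $A_z:=\{x\in A:|x^*-z|\le\lambda\}$. Since $\int_S|A_z|\,dz=\lambda^d\omega_d|A|$, we can fix $z\in S$ with
\begin{equation}\label{cap count}
|A_z|\ge\frac{\lambda^{d-1}}{15d^2}|A|.
\end{equation}

We claim that $A_z$ lies in a flat cap. Put $\nu:=z-p(z)$, so that $|\nu|\ge\rho/2$. For $x\in A_z$, put $\nu':=x^*-p(x)$ and $y:=p(z)-p(x)$. Then $|y|\le\lambda$ and $|\nu-\nu'|\le2\lambda$. Applying \eqref{normal} at $z$ and at $x^*$ gives
\[0\le\langle\nu,y\rangle\le\langle\nu-\nu',y\rangle\le2\lambda^2.\]
As $|x-p(x)|\le2\lambda^2$, we conclude that
\[|x-p(z)|\le(1+1/d)\lambda,\qquad\bigl|\langle\nu/|\nu|,\,x-p(z)\rangle\bigr|\le6d\lambda^2.\]

Let $T$ be the linear map which divides the component along $\nu$ by $12d^2\lambda^2$, and the orthogonal component by $(1+3/d)\lambda$. Because $\bigl(\frac{d+1}{d+3}\bigr)^2+\frac1{4d^2}\le1$, the set $A':=T(A_z-p(z))$ lies in the unit ball. We move to $(T\Lambda,A')$, which has $V'\le250d^2\lambda^{d+1}V$. Since $3750d^4\le K^\ep$, the bound \eqref{cap count} gives
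\[g\ge(2-\ep)\log K,\qquad\ell\le(d-1+\ep)\log K.\]
These imply $\ell\le(\frac{d-1}2+\ep d)g$. Finally, the dual of $T\Lambda$ is $T^{-1}\Lambda^*$, whose non-zero vectors have length at least $K^{-2}$. So the first bullet of Lemma~\ref{slicing} restores thickness and preserves the required inequalities.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{increment}]
Apply Lemma~\ref{filling}. In case (a) we are done by Lemma~\ref{lifting}, so assume (b). Set $\delta:=K^{-2}$ and $c:=s/h\in\conv A$, and let
\[Q:=\delta c+(1-\delta)\conv A.\]
Every point of $A$ is within $2\delta$ of $Q$. By Lemma~\ref{shell}, it is enough to show that $A\cap Q=\emptyset$.

Suppose that $y\in A\cap Q$. By Carath\'eodory's theorem, $y=\delta c+(1-\delta)\sum_{i=0}^d\theta_ix_i$, for some $x_i\in A$ and some $\theta_i\ge0$ with sum $1$. Equivalently,
\[s-hy+\sum_{i=0}^d\frac{h(1-\delta)\theta_i}{\delta}(x_i-y)=0.\]
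Let $m_i:=\lfloor h(1-\delta)\theta_i/\delta\rfloor$. Then
\[v:=hy-s-\sum_{i=0}^dm_i(x_i-y)\]
lies in $\Lambda$, and $|v|\le2(d+1)\le4d$. We have
\[(s+v)+\sum_im_ix_i=\Bigl(h+\sum_im_i\Bigr)y.\]
By (b), the left-hand side is a sum of $h+\sum_im_i\le h/\delta\le k$ elements of $A$, not all equal. Adding copies of $y$ to both sides produces a non-constant solution to \eqref{average}, a contradiction.
\end{proof}

\section{Conclusion}

We close with one more application, and with the obstacles to smaller $k$.

\subsection{Non-convex equations}

A translation-invariant equation has \textit{genus one} if no non-empty proper subset of its coefficients sums to zero. Ruzsa \cite{ruzsa} asked whether every such equation has solution-free sets of size $N^{1-o(1)}$, as \eqref{average} does. For \eqref{average} this holds for all $k\le N^{o(1)}$. For the genus one equation
\begin{equation}\label{two averages}
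\frac{x_1+\dots+x_k}{k}=\frac{y_1+\dots+y_{k+1}}{k+1},
\end{equation}
solution-free sets instead have size $N^{o(1)}$ throughout the range of Theorem~\ref{main}. (This does not answer Ruzsa's question, which is about a fixed equation.)

\begin{thm}
Let $N,k,\ep$ be as in Proposition~\ref{main bound}. If \eqref{two averages} has only constant solutions in $A\subset[N]$, then $|A|\le N^{2\ep}$.
\end{thm}
\begin{proof}
Consider an admissible configuration $(\Lambda,A)$ with $|A|\ge2$, in which \eqref{two averages} has only constant solutions. We claim that there is a move to a thick configuration with $g\ge1/2$ and $\ell\le\ep g$. Given this, the iteration of Section~\ref{finishing} has total loss at most $\ep(n+\beta+1)\le2\ep n$, which proves the theorem.

By Lemma~\ref{lifting}, we may assume that Lemma~\ref{filling}(b) holds. Let $c:=s/h$ and $Q:=\frac12c+\frac12\conv A$.

Suppose that $Q$ contains a point $y$ of the coset $A+\Lambda$, and let $l\in\{k,k+1\}$. As $h\le l/2$, we can write $ly=s+(l-h)\sum_{i=0}^d\theta_ix_i$, where $x_i\in A$ and the $\theta_i\ge0$ have sum $1$. Choose integers $m_i\ge0$ with sum $l-h$ and with $|m_i-(l-h)\theta_i|\le1$. Then $v:=ly-s-\sum_im_ix_i$ lies in $\Lambda$, and $|v|\le d+1$. So $ly$ is a sum of $l$ elements of $A$, not all equal. The two values of $l$ give a non-constant solution to \eqref{two averages}, which is impossible.

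Hence $Q$ misses this coset, and so does a small closed neighbourhood of $Q$. John's theorem, applied to that neighbourhood, gives a centred ellipsoid $E$ and a point $z$ such that $z+E$ misses the coset and $Q\subset z+d\cdot E$. By transference in the norm with unit ball $E$, some non-zero $\xi\in\Lambda^*$ satisfies $|\langle\xi,\cdot\rangle|\le d/2$ on $E$. So $\xi$ varies by at most $d^2$ on $Q$, and takes at most $2d^2+1\le3n^2$ values on $A$. The two bullets of Lemma~\ref{slicing} now give the claimed move.
\end{proof}

\subsection{Shorter averages}\label{short}

The lower bound on $k$ enters in two places. Lemma~\ref{filling} spends a power of $\log N$ in summands to reduce every obstruction to a single character. Doing something comparable with boundedly many summands appears to require a strong form of the polynomial Bogolyubov conjecture. Lemma~\ref{shell} loses a power of $d$, so it is useful only for shells thinner than a negative power of $d$. Our argument needs polynomially many summands in $d$ to confine the set to such a shell.

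By \cite{hunter,EHPS}, the conclusion of Theorem~\ref{main} fails for $k=2$. It seems natural to conjecture that it holds whenever $k\le N^{o(1)}$ tends to infinity, however slowly.

\end{document}
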